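# Homological stability for sections of del Pezzo fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi:\mathcal X\to B$ be a del Pezzo fibration of degree at least $3$ over a complex curve. We prove that, for classes in the interior of the nef cone, the space of sections has the integral homology of the space of continuous sections in a range that grows linearly with the height. There is no restriction on the genus of $B$, the Picard rank, or the singular fibers. In degrees $1$ and $2$ the same holds away from finitely many rays of classes. The main tool is a homological version of Movable Bend-and-Break.

## 1. Introduction

Over a global function field, counting rational points of bounded height on a Fano variety means counting points on the spaces of sections of an integral model. Ellenberg and Venkatesh [EV05] observed that Manin's Conjecture should therefore reflect a stabilization of the homology of these spaces. In this paper we prove such a stabilization for del Pezzo fibrations over $\mathbb C$ and identify the limit.

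**Definition 1.1.** A *del Pezzo fibration* is a morphism $\pi:\mathcal X\to B$ from a smooth complex projective threefold to a smooth projective curve, whose general fiber $F$ is a del Pezzo surface. Its *degree* is $K_F^2$.

### 1.1. Overview of goals and motivation

Lehmann and Tanimoto [LT24, §1.1] propose three principles for sections in sufficiently positive classes:

1. they move in families of the expected dimension;
2. the number of families is the order of a Brauer group;
3. the families satisfy motivic or homological stability.

For del Pezzo fibrations they prove the first, and they establish Movable Bend-and-Break as a tool for the second. They leave the second as a conjecture and the third as a question. Our goal is the third principle. We obtain the second from the case of $H_0$.

### 1.2. Main results

Let $\mathcal X^{sm}$ be the locus where $\pi$ is smooth. For a numerical class $\alpha$, let $\mathrm{Sec}_\alpha$ be the scheme of sections of class $\alpha$, with its analytic topology. Let $\Gamma_\alpha$ be the space of continuous sections of $\mathcal X^{sm}\to B$ of class $\alpha$.

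Fix the class $\alpha_0$ of a continuous section. Its *intersection profile* $\lambda$ records which component of each fiber it meets. Every class with this profile can be written as $\alpha=\alpha_0+\gamma$, with $\gamma$ in the monodromy invariant part $N_1(F)^{mon}_{\mathbb R}$. We measure height by $d=-K_F\cdot\gamma$.

**Definition 1.2.** A class in $N_1(F)_{\mathbb R}$ is *admissible* if it is ample and is not proportional to the class of a rational curve of anticanonical degree at most $2$. A closed cone is admissible if its nonzero elements are.

In degree at least $3$ every ample class is admissible. In degree $2$ one removes the ray of $-K_F$. In degree $1$ one also removes the rays of $-K_F+E$ for the $(-1)$-curves $E$.

#### 1.2.1. Homological stability

**Theorem 1.3.** *Let $\pi:\mathcal X\to B$ be a del Pezzo fibration, and fix $\alpha_0$ and an admissible cone in $N_1(F)^{mon}_{\mathbb R}$. There are constants $c,c'>0$ such that, for all $\gamma$ in this cone, the map*
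$$H_i(\mathrm{Sec}_\alpha,\mathbb Z)\longrightarrow H_i(\Gamma_\alpha,\mathbb Z)$$
*is an isomorphism for $i\le cd-c'$.*

The proof gives the same result for sections through a linear number of prescribed points (Theorem 8.4).

**Remark 1.4.** The theorem says nothing on the excluded rays. In particular it does not cover fibrations of degree $1$ or $2$ whose generic fiber has Picard rank one. On these rays, multiple covers of conics can form additional components. Our arguments use complex analysis, and we prove no point count over finite fields.

#### 1.2.2. Counting components

Let $\mathcal X_\lambda\subset\mathcal X^{sm}$ be the complement of the fiber components not selected by $\lambda$.

**Corollary 1.5.** *In Theorem 1.3, suppose that $d$ is large and that $\alpha-\alpha_0$ comes from $H_2(F,\mathbb Z)$. Then $\mathrm{Sec}_\alpha$ has exactly $|\mathrm{Br}(\mathcal X_\lambda)|$ irreducible components. Each is dominant and has the expected dimension.*

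If all fibers are irreducible, then $\mathrm{Br}(\mathcal X_\lambda)=\mathrm{Br}(\mathcal X)$ by purity. This is the number predicted by [LT24, Conjecture 1.4]. For reducible fibers the prediction needs the above correction.

**Example 1.6.** The fibration $sx^3+ty^3+(t+s)z^3+(t+2s)w^3=0$ has rational total space, and its generic fiber has Brauer group $\mathbb Z/3$ [LT24, Example 1.8]. Blow up a smooth point of each of the four singular fibers, and let $\lambda$ select the exceptional divisors. Every fiber of $\mathcal X_\lambda$ is simply connected, so all residues vanish and $\mathrm{Br}(\mathcal X_\lambda)=\mathbb Z/3$. There are thus three components, although the total space has trivial Brauer group.

#### 1.2.3. Homological Movable Bend-and-Break

Movable Bend-and-Break degenerates a single section to a comb with a free tooth. Theorem 7.2 does this for homology classes of degree up to $cd$.

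The difficulty is that sections may degenerate into an accumulating surface, such as the surface swept out by a line of the generic fiber. We avoid analyzing these degenerations. A Lefschetz theorem applied at many points of $B$ moves almost all of the height into very free vertical curves, which we call leaves. What remains may be badly obstructed, but it has small degree, so the leaves can be deformed without disturbing it.

Theorem 7.2 implies that adding a tooth acts invertibly on the lowest relative homology group of $(\Gamma_\alpha,\mathrm{Sec}_\alpha)$. A gluing argument shows that every class is killed by adding enough teeth. Hence this group vanishes.

### 1.3. Relations with other work

For the trivial family over $\mathbb P^1$, Theorem 1.3 is a homological form of the conjecture of Cohen, Jones and Segal [CJS00], which goes back to Segal's theorem for projective space [Seg79]. Versions are known for constant del Pezzo surfaces of degree $5$ [DT24] and, in a cone of classes, of degree $4$ [DLTT25]. Those papers use a homological sieve. Tanimoto [Tan26] studies Manin's Conjecture for quartic del Pezzo fibrations.

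Beraldo [Ber26] proved that spheres in a rationally connected variety model the double loop space after infinitely many stabilizations. This does not control any fixed class. Section 8.2 is an adaptation of his argument, which builds on work of Donaldson and Gournay.

Section 5 follows the strategy of [LT24, Theorem 7.2], which uses an idea of Shen. Breaking off a rational curve of nearly full degree is due to Jovinelly, Lehmann and Riedl [JLR26]. The weighted rescaling in Section 6 is related to their construction and to the weighted jets of [DGG+26]. Section 4 uses sprays in the sense of Gromov, and is an analytic counterpart of the theorem of Grinberg, Kazhdan and Drinfeld on arcs.

## 2. Preliminaries

Homology has coefficients in an arbitrary field unless stated otherwise. We write $g$ for the genus of $B$ and $T$ for the relative tangent bundle. We let $B^\circ\subset B$ be a dense affine open set over which the fibers are smooth del Pezzo surfaces, and we shrink it finitely many times.

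Fix a convex admissible cone $\mathsf C\subset N_1(F)^{mon}_{\mathbb R}$ with nonempty interior. Fix also an admissible cone $\mathsf C^+\subset N_1(F)_{\mathbb R}$ containing $\mathsf C\setminus 0$ in its interior. Very general fibers are abstractly isomorphic to the geometric generic fiber, so constants attached to $F$ are the same for all of them.

### 2.1. Spaces of sections

A section $\sigma$ is *$k$-free* if $H^1(\sigma^*T(-D))=0$ for all effective divisors $D$ of degree at most $k$. We regard maps $\mathbb P^1\to F$ as sections of $\mathbb P^1\times F$. Thus free means $1$-free and very free means $2$-free.

Let $S\subset B^\circ$ be finite and let $y\in\prod_{b\in S}\mathcal X_b$. We write $\mathrm{Sec}_\alpha(y)$ and $\Gamma_\alpha(y)$ for the sections through $y$. Let $U_\alpha(y)\subset\mathrm{Sec}_\alpha(y)$ be the smooth open set where $H^1(\sigma^*T(-S))=0$.

### 2.2. Rational curves on del Pezzo surfaces

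Degrees on $F$ are anticanonical. *Lines* and *conics* are rational curves of degree $1$ and $2$. We use the following standard consequences of generic smoothness:

- In bounded degree, every rational curve through a general point is free.
- Rational curves of degree $e$ move in dimension at most $e-1$, and maps of degree $e$ in dimension at most $2e+2$.
- Each point lies on finitely many conics, since a general conic in a moving family has trivial normal bundle.

**Theorem 2.1** ([Tes09], [BLRT23]). *Let $\beta$ be an integral nef class of degree at least $3$ which is not a multiple of the class of a conic. Then the free maps $\mathbb P^1\to F$ of class $\beta$ form a nonempty irreducible variety.*

**Lemma 2.2.** *There is an integral class $s$ in the interior of $\mathsf C$ with the following properties. Let $\mathcal T$ be the variety of very free maps $R:\mathbb P^1\to\mathcal X_b$ of class $s$, for $b\in B^\circ$, and let $\mathrm{ev}(R)=R(\infty)$.*

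1. *The map $\mathrm{ev}:\mathcal T\to\pi^{-1}(B^\circ)$ is smooth, and every fiber contains a map ramified at $\infty$.*
2. *The fibers of $\mathrm{ev}$ are connected outside a Zariski closed set $Z$ containing no fiber of $\pi$.*

*Proof.* It suffices to treat the geometric generic fiber. Finitely many families of very free curves, of classes $\beta_i$, cover $F$ [KMM92]. Let $s_0$ be a sufficiently divisible class in the interior of $\mathsf C$. Attach free curves of class $s_0-\beta_i$ and smooth. This gives a very free curve of class $s_0$ through every point. Put $s=2s_0$. Double covers then give (1).

The nef cone is generated by classes of conic pencils and pullbacks of lines in $\mathbb P^2$, so we may assume that $s$ is a sum of such classes. For a general point $x$, join one curve of each class at $x$. These stable maps form an irreducible family of smooth points of the fiber of evaluation over $x$. So the geometric generic fiber of evaluation has a Galois invariant component. By Theorem 2.1 it is the only component. (This argument is due to Kollár.) ∎

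We call the members of $\mathcal T$ *teeth*.

### 2.3. Combs

Let $A\subset B^\circ\setminus S$ be finite, with a local coordinate $z_b$ at each $b\in A$. For $\epsilon\in[0,1)^A$, let $B_\epsilon$ be the fiber of the family obtained by blowing up the loci $z_b=\epsilon_b=0$. When $\epsilon_b=0$ it has a rational tail with coordinate $w=z_b/\epsilon_b$, attached at $w=\infty$.

Let $W_A$ be the space of pairs $(\epsilon,\sigma)$, where $\sigma:B_\epsilon\to\mathcal X$ is a holomorphic map over $B$, of class $\alpha$, through $y$. We require that the tails be teeth and that $H^1(\sigma^*T(-S))=0$.

This space is a manifold with corners. For $I\subset A$, the open face with teeth exactly at $I$ is $D_I\times(0,1)^{A\setminus I}$, where
$$D_I=\{(\sigma,(R_b)_{b\in I}):\ \sigma\in U_{\alpha-|I|s}(y),\ R_b\in\mathcal T,\ R_b(\infty)=\sigma(b)\}.$$
Filtering by faces gives a spectral sequence
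$$E^1_{p,q}=\bigoplus_{|I|=p}H_q(D_I)\Longrightarrow H_{p+q}(W_A,\partial W_A).\tag{2.1}$$
Its first differential is the alternating sum of the maps that smooth one tooth. For $A\subset A'$ we map $W_A\to W_{A'}$ by giving the new parameters positive values.

Define $W_A^{top}$ and $D_I^{top}$ in the same way, using continuous maps to $\mathcal X^{sm}$ whose tails are teeth.

**Lemma 2.3.** *We have $H_i(W_A^{top},\partial W_A^{top})=0$ for $i<|A|$.*

*Proof.* Grafting a sphere can be undone up to homotopy by grafting its mirror image. So grafting identifies $D_I^{top}$, up to homotopy, with the pullback of $\prod_{b\in I}\mathcal T_b\to\prod_{b\in I}\mathcal X_b$ along the evaluation fibration of $\Gamma_\alpha(y)$. The homotopy fibers of $\partial W_A^{top}\to W_A^{top}$ are therefore joins of $|A|$ nonempty spaces. ∎

## 3. Expected dimension of sections

**Lemma 3.1.** *Fix an admissible cone. There is $\eta>0$ such that, for $\gamma$ in this cone and $d$ large, the sections in $\mathrm{Sec}_\alpha$ which are not $\eta d$-free form a set of dimension at most $(1-\eta)d$.*

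*Proof.* Suppose that $V$ is an irreducible family of such sections of larger dimension. By Serre duality, $\sigma^*T$ has a line bundle quotient of degree at most $\eta d+2g-2$ for each $\sigma\in V$.

Fix the values of $\sigma$ at $\lfloor\eta d\rfloor+2g-1$ points. This gives a subfamily of dimension at least $(1-3\eta)d-O(1)$ whose tangent vectors lie in a line subbundle of $\sigma^*T$. It therefore sweeps out a surface. Let $\mathcal Y\to B$ be a resolution of this surface. Its general fiber $E$ is rational by Bend-and-Break.

The irregularity of $\mathcal Y$ is $g$, and containing a general fiber imposes at most two conditions on a linear system of sections. So a general member is linearly equivalent to $kE$ plus an effective divisor, where $2k\ge(1-3\eta)d-O(1)$.

Let $L$ be a basepoint free divisor on the generic fiber of $\pi$. We may assume that the map it defines is a morphism on $\mathcal Y$. The degree of this map on a section is $L\cdot\gamma+O(1)$. Hence
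$$L\cdot(\gamma-kE)\ge-O(1).$$
Apply this to finitely many $L$ generating the invariant nef cone. The class $-K_F$ is a positive combination of them. For small $\eta$ we conclude that $E$ has degree at most $2$.

If $E$ is a conic, the same inequalities give $|\gamma-kE|=O(\eta d)$. If $E$ is a line, there are finitely many possible surfaces, and $\gamma$ is a multiple of $E$ up to a bounded error. Both contradict admissibility when $\eta$ is small and $d$ is large. ∎

We take $\eta$ small enough for the lemma to apply both to $\mathcal X$ and to $\mathbb P^1\times F$, with classes in $\mathsf C^+$.

**Corollary 3.2.** *Suppose $|S|\le\eta d/4$ and $d$ is large. Then $\mathrm{Sec}_\alpha(y)$ is a local complete intersection of the expected dimension. The sections which are not $\eta d$-free have codimension at least $\eta d/3$. Removing a Zariski closed set of them does not change homology in degrees at most $\eta d/4$.*

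*Proof.* Every component has at least the expected dimension $d-2|S|+O(1)$, so the first two claims follow from Lemma 3.1. On a local complete intersection the shifted constant sheaf is perverse. Hence cohomology with support in a closed subset vanishes below its codimension. ∎

## 4. Cutting and regluing

We need to modify a section near a bubble without knowing anything about the bubble.

**Construction 4.1.** Let $L$ be very ample on $\mathcal X$, and let $x=(x_0,\dots,x_n)$ be a basis of its sections. Consider vector fields on the $\mathbb C^*$-bundle $L^{-1}\setminus0$ which are vertical over $B$ and homogeneous of weight $m$. They are the sections of a fixed coherent sheaf twisted by $L^m$. Fix $m>0$ such that finitely many of them, $\zeta_1,\dots,\zeta_Q$, generate this sheaf.

For $p\in\mathcal X$ and small $h\in(L_p^{-m})^Q$, flow for unit time along $\sum h_a\zeta_a$. This gives a point $\Theta(p,h)$ in the same fiber as $p$, together with an identification of the fibers of $L$ at the two points. We have $\Theta(p,0)=p$. For $p\in\mathcal X^{sm}$, the map $\Theta(p,\cdot)$ is a submersion to the fiber of $\pi$.

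Let $\sigma$ be a section $\sigma'$ together with vertical curves of $L$-degrees $\mu_b$. Put $\mathcal L(\sigma)=\sigma'^*L(\sum\mu_bb)$. The $x_i$ give a tuple $x(\sigma)$ of sections of this bundle, with common zeros of order $\mu_b$. The pair $(\mathcal L(\sigma),x(\sigma))$ varies continuously in families.

The *size* of a local section $h$ of $(\mathcal L(\sigma)^{-m})^Q$ is the function $|h|\,|x(\sigma)|^m$. If the size is small, then $\Theta(\sigma,h)$ is defined and has the same vertical curves as $\sigma$. It depends continuously on $(\sigma,h)$, even as $\sigma$ degenerates.

**Construction 4.2.** Let $P(u)$ be a tuple of polynomials defining a map $f:\mathbb P^1\to F$, with common zeros of order $\mu_p$ at points $u_p$. Cut $\mathbb P^1$ along small circles around the $u_p$. Suppose we are given holomorphic maps $\sigma_p$ on the discs, with lifts close to $P$.

The *matching problem* asks for a holomorphic map $k$ on the complement of the discs, close to $f$, and for small holomorphic functions $h_p$ on the discs, such that
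$$\Theta(\sigma_p,h_p)=k\quad\text{on each circle.}$$
We work with maps that are Hölder continuous up to the circles. A solution glues to a holomorphic map.

The equations depend only on the boundary values of the lifts. When these equal $P$, the linearization is a Čech differential with cokernel $H^1(f^*T(-\sum m\mu_pu_p))$. If this group vanishes, the implicit function theorem corrects any sufficiently good approximate solution. The correction depends continuously on the data, and holomorphically on holomorphic parameters. It is bounded by a constant times the mismatch.

**Lemma 4.3.** *There is a constant $C$ with the following property. Let $f_\rho:\mathbb P^1\to F$ be a holomorphic family over a punctured disc, with constant restriction to a divisor $\Sigma$ of degree $N$. Suppose that it converges to a map $f'$ with bubbles of total degree $e$ over $u_1,\dots,u_k$, and that $f'$ is $(N+Ce)$-free.*

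*Then there is a holomorphic family of cycles $f_{\rho,\rho'}$ in $\mathbb P^1\times F$ over a small bidisc, with $f_{\rho,\rho}=f_\rho$. For $\rho\rho'\ne0$ they are maps with the same restriction to $\Sigma$. For $\rho\neq0$ the cycle $f_{\rho,0}$ has bubbles only over $u_1$.*

*Proof.* Solve the matching problem with $f_{\rho'}$ on the first disc and $f_\rho$ on the others. Start from $k=f_\rho$ and $h_p=0$, and use only corrections that vanish on $\Sigma$. The freeness of $f'$ kills the cokernel. The resulting family of cycles is continuous, and it is holomorphic off the axes, hence everywhere. ∎

## 5. Movable Bend-and-Break with fixed jets

Fix an effective divisor $\Sigma\subset\mathbb P^1$ of degree $N$. Let $\Phi$ be a component of the scheme of maps $\mathbb P^1\to F$ of degree $v$ with a given restriction to $\Sigma$. Assume that its general member is $(N+1)$-free. Then $\dim\Phi=v+2-2N$.

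**Lemma 5.1.** *Consider a connected cycle in $\mathbb P^1\times F$ made of the graph of a map $f'$ and vertical rational curves. Suppose that it has degree $v$ and contains $n$ general points, of which $n'$ lie on the graph. Then $v\ge2n-2+(n-n')/2$. If $n'>0$, then $f'$ is $n'$-free.*

*Proof.* Among the other $n-n'$ points, let $k_2$ be the number whose fiber contains vertical curves of total degree $2$. Let $k_3$ count the rest. If $f'$ has degree $v'$, then $v\ge v'+2k_2+3k_3$.

A point of the first kind lies on one of the finitely many conics through the corresponding value of $f'$. Since the points are general, $f'$ moves in dimension at least $2n'+k_2$.

If $n'>0$, then $f'$ is free, so $v'+2\ge2n'+k_2$. If $n'=0$, then $2v'+2\ge k_2$. Both cases give the inequality. The last claim follows from generic smoothness of evaluation at the $n'$ points. ∎

**Lemma 5.2.** *There is a constant $C$ such that, if $v\ge C(N+1)$, the closure of $\Phi$ contains a stable map $f'\cup R$. Here $f'$ is $(N+1)$-free and $R$ is a free curve attached away from $\Sigma$.*

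*Proof.* Write $f^*T(-\Sigma)=\mathcal O(a)\oplus\mathcal O(b)$ with $0\le a\le b$, for general $f\in\Phi$. Thus $v=a+b+2N$.

**Case 1: $b-a>2N+2$.** The members through $a+1$ general points of $\mathbb P^1\times F$ form a family of dimension $b-a$. Its tangent vectors lie in a line subbundle. As in Lemma 3.1, it sweeps out a surface with rational general fiber $E$. The curve $E$ is free, since these surfaces cover $\mathbb P^1\times F$.

Choose a resolution $\mathcal Y$ on which the ideals of the points and of the prescribed jets become invertible. Let $C$ be a general member, and put $q=C^2\ge b-a-1$. By [LT24, Theorem 4.5], one of the following holds:

- $C\sim C'+E$ for a section $C'$;
- $C\sim C_0+qE$ for an effective divisor $C_0$.

In the second case the image of $C_0$ contains the $a+1$ points. Lemma 5.1 then gives $v\ge2a+2(b-a-1)$, contrary to our assumption.

In the first case $C'$ meets each vertical curve as $C$ does, so it has the prescribed jets and contains the general points. Generic smoothness shows that it is $(N+1)$-free. Then $C'\cup E$ is the required map.

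**Case 2: $b-a\le2N+2$.** Require the graph to contain $a$ general points and to meet $b-a+1$ general complete intersection curves. This leaves a one-parameter family. By the rigidity lemma, some limit has a vertical component in the fiber of the first point $(u_1,y_1)$.

Let $f'$ be the horizontal part of this limit. By Lemma 5.1, it contains at least $a-8(N+1)$ of the points, and the vertical part has degree $e\le20(N+1)$. So Lemma 4.3 applies when $v/(N+1)$ is large.

The conditions have total codimension $\dim\Phi-1$ on any family of cycles. Hence the limit is a general point of a boundary divisor $\Delta$ in the normalization of the closure of $\Phi$ in the Chow variety. The family of Lemma 4.3 lifts to this normalization, and all boundary points near our limit lie on $\Delta$. It follows that the vertical part is a single connected cycle $R$ over $u_1$.

In particular $f'$ has the prescribed jets, so it moves in dimension at most $\dim\Phi-e$. It does not map into $R$, since it contains more than $e$ general points. So $f'$ and the cycle $R\subset F$ determine the attaching point up to finitely many choices. Therefore $R$ moves in dimension at least $e-1$, which forces it to be reduced and irreducible.

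Finally, $R$ contains $y_1$: either this point lies on the vertical part, or it equals $f'(u_1)\in R$. So $R$ is free. ∎

**Proposition 5.3.** *There is $\eta'>0$ with the following property. Let $f$ be an $(N+1)$-free map of degree $v$, with class in $\mathsf C^+$. Suppose $N+1\le\eta'v$ and $0\notin\Sigma$.*

*Then there is a path $f_\tau$, for $0\le\tau\le1$, with $f_0=f$, with constant restriction to $\Sigma$, and with $H^1(f_\tau^*T(-\Sigma))=0$. For $\tau<1$ the domain is $\mathbb P^1$. The map $f_1$ has one tail, which is a tooth attached at $0$, with coordinate $w=u/(1-\tau)$.*

*Proof.* Apply Lemma 5.2 repeatedly. All curves that occur are unobstructed relative to $\Sigma$. So after each step we may move the earlier vertical curve onto the new one and smooth their union, as in the proofs of [LT24, Corollary 7.6 and Theorem 7.7]. We reach a map $f''\cup R$, where $f''$ has degree $O(N+1)$ and $R$ is free.

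For small $\eta'$, both $[R]$ and $[R]-s$ are admissible of large degree. By Theorem 2.1, $R$ degenerates to $R_1\cup R_2$, with $R_1$ free and $R_2$ a tooth. We may keep the attaching point on $R_1$. Indeed, such pointed curves dominate $F$, so they occur in every component of a general fiber of evaluation.

Now smooth $f''\cup R_1$. By Lemma 2.2(2), we can move the tooth to $0$. The resulting map and $f$ are smooth points of the same component, which gives the path. ∎

## 6. Bend-and-Break at many points

Let $\gamma\in\mathsf C$. We choose a small constant $\theta>0$, then a large constant $\delta_0$, and then a large constant $M$. Put $r=\lfloor d/M\rfloor$. Choose very general points $b_1,\dots,b_r$ outside $A\cup S$, with local coordinates $z_j$. We call them *sites*.

### 6.1. A compactification

Choose very ample classes $L_1=L|_F,L_2,\dots$ which span $N^1(F)_{\mathbb R}$ and satisfy $-K_F=\sum\kappa_aL_a$ with all $\kappa_a>0$. Choose a Galois cover $\nu:B'\to B$ such that they extend to line bundles on $\mathcal X^{sm}\times_BB'$, with tuples of sections $x_a$ embedding the fibers over $B^\circ$. For $a=1$ we use the pullback of $(L,x)$.

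As in Construction 4.1, a point $\sigma\in W_A$ gives line bundles $\mathcal L_a$ on $B'$ with sections $x_a(\sigma)$. Taking norms shows that $\deg\mathcal L_a$ depends only on $\alpha$ and equals $\deg\nu\cdot(L_a\cdot\gamma)+O(1)$. Let $M_a$ be the least integer with $rM_a\deg\nu>\deg\mathcal L_a$. Then
$$M_a=L_a\cdot\gamma/r+O(1).$$

Let $\mathcal G$ parametrize the following data:

- line bundles $\mathcal L_a$ of these degrees;
- points $p_j\in\mathcal X_{b_j}$;
- isomorphisms of $\mathcal L_a|_{b'}$ with the fiber of $L_a$ at $(p_j,b')$, for all $b'$ over $b_j$.

Its dimension is $O(r)$. The map $\sigma$ determines a point of $\mathcal G$, and this point fixes the values of the $x_a(\sigma)$ over the sites.

Let $\mathbb A\to\mathcal G$ be the affine bundle of $M_a$-jets at these points with the fixed values. We obtain a map $\kappa:W_A\to\mathbb A$. By the choice of $M_a$, the jets determine the sections $x_a(\sigma)$.

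Give the $l$-th Taylor coefficient weight $l$. This compactifies $\mathbb A$ to a weighted projective bundle $\overline{\mathbb A}\to\mathcal G$. Let $H$ be its divisor at infinity.

Suppose that $\kappa(\sigma)$ tends to a point of $H$. Define the scale $t>0$ by $t^{-1}=\sum|c_l|^{1/l}$, summed over all Taylor coefficients $c_l$ with $1\le l\le M_a$ in continuously chosen frames. The norm of $x_a(\sigma)$ is $O(t^{-M_a})$. So in the coordinate $u=z_j/t$, a subsequence converges on compact sets to a tuple of polynomials of degree at most $M_a$, which is nonzero at $u=0$.

These polynomials define a map $f_j:\mathbb P^1\to\mathcal X_{b_j}$ with $f_j(0)=p_j$. We call it the *leaf* at $j$, and write $\beta_j$ for its class. Each common zero $u_p$ carries a bubble through $f_j(u_p)$, of some nonzero effective class $\gamma_p$. The order of the zero is $L_a\cdot\gamma_p$. The point of $H$ is determined by its image in $\mathcal G$, the leaves, and the pairs $(u_p,\gamma_p)$. We have
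$$L_a\cdot\Big(\beta_j+\sum\gamma_p\Big)\le M_a.\tag{6.1}$$
Put $\delta_j=\sum_a(M_a-L_a\cdot\beta_j)$.

**Definition 6.1.** The point $p_j$ is *general* if it lies on no non-free rational curve of $L$-degree at most $M_1$. The site $j$ is *good* if $p_j$ is general, $\delta_j\le\delta_0$, and $f_j$ is $\eta M/2$-free.

If $\delta_j\le\delta_0$, then $\beta_j=\gamma/r+O(\delta_0)$. Hence $\beta_j\in\mathsf C^+$ for large $M$.

### 6.2. A Lefschetz theorem

**Proposition 6.2.** *Given $\theta$, there is $\delta_0$ such that for all large $M$ there are $c,c'>0$ with the following property. Suppose $i+|S|\le cd-c'$. Then there is a compact set $K\subset H$ of limits, each having at most $\theta r$ sites that are not good. For every neighborhood of $K$, the group $H_i(W_A,\partial W_A)$ is generated by relative cycles which map into that neighborhood.*

*Proof.* By (2.1), we may discard the curves with more than $i+1$ teeth. We may also discard from $\mathcal G$ the locus where more than $i$ of the points $p_j$ are not general. Indeed, evaluation at the sites is smooth on the locus of sufficiently free sections, so by Corollary 3.2 the preimage of this locus has codimension at least $i+1$ in each $D_I$. Call the remaining space $W$.

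**Step 1: dimension of the bad limits.** Suppose $p_j$ is general. Then the leaves through $p_j$ of class $\beta_j$ move in dimension $-K_F\cdot\beta_j$. A bubble of degree one is a line, so it can sit at only finitely many points of a given leaf. Every other bubble has degree at least two and contributes at most one parameter $u_p$. By (6.1), the data at the site move in dimension at most
$$-K_F\cdot\beta_j-\tfrac12K_F\cdot\sum\gamma_p\ \le\ M+C_1-c_1\delta_j,$$
where $C_1,c_1>0$ are independent of $\delta_0$ and $M$.

If the site is not good, this dimension is at most $M+C_1-c_1\delta_0$. When the failure is a lack of freeness, this follows from Lemma 3.1 for large $M$. If $p_j$ is not general, we use the trivial bound $O(M)$.

So the limits with more than $\theta r$ bad sites lie in a Zariski closed set $H^{bad}$ with
$$\dim H^{bad}\le d+O(r)+O(iM)-(\theta r-i)c_1\delta_0.$$
For $\delta_0$ large and $c$ small, this is at most $d-r$.

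**Step 2: Artin vanishing.** Let $\mathcal F$ be the direct image under $\kappa$ of the constant sheaf on the interior of $W$, extended by zero to $W$. It computes $H^*(W,\partial W)$.

Resolving by faces shows that $\mathcal F$ is an iterated extension of the direct images of the constant sheaves on the $D_I$, shifted by $[-|I|]$. Each $D_I$ is smooth of dimension $d-2|S|+O(1)$. Its map to $\mathbb A$ is algebraic, with fibers of dimension $O(i+1)$. So $\mathcal F$ is constructible and lies in perverse degrees at least
$$n=d-2|S|-O(i+1).$$

For an affine morphism, direct image with proper supports preserves lower bounds on perverse degree [BBD82, §4.1]. Let $\overline{\mathcal F}$ be the derived direct image of $\mathcal F$ on $\overline{\mathbb A}$. It follows that restriction from $\overline{\mathbb A}$ to $H$ is injective on the cohomology of $\overline{\mathcal F}$ in degrees below $n-\dim\mathcal G$.

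The set $H$ is locally defined by one equation, so $\overline{\mathcal F}|_H$ lies in perverse degrees at least $n-1$. Hence restriction to $H\setminus H^{bad}$ is injective in degrees below $n-1-\dim H^{bad}$. Both bounds exceed $i$ when $c$ is small and $c'$ is large.

By constructibility, restriction to some compact set $K$ in the support of $\overline{\mathcal F}|_{H\setminus H^{bad}}$ is still injective. This restriction factors through every neighborhood of $K$. Dualizing proves the proposition. ∎

## 7. Homological Movable Bend-and-Break

From now on we use only the bundle $\mathcal L(\sigma)$ on $B$. Give it the Hermitian metric whose curvature is proportional to a fixed area form. This metric is unique up to a constant.

Take disjoint coordinate discs $|z_j|<2$, and fix a potential for the curvature on each. A *standard frame* $e_j$ is a holomorphic frame whose norm is given by this potential. Put
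$$P_{\sigma,j}(u)=(x(\sigma)/e_j)(tu).$$
These tuples are defined up to phases and one common scalar, which we normalize continuously on each neighborhood considered.

Over a compact subset of $\mathcal G$, standard frames differ from those of Section 6 by uniformly bounded units. So as $\kappa(\sigma)$ approaches $K$, we have $t\to0$, and $(P_{\sigma,j})_j$ approaches a compact set $\widetilde K$ of polynomial tuples.

Declare the first $\lceil2\theta r\rceil$ sites *movable*, and put $A'=A\cup\{b_1,\dots,b_r\}$.

**Lemma 7.1.** *Suppose that $\theta$ is small and $M$ is large. Let $P\in\widetilde K$, and let $j$ be a good movable site for $P$. Let $G$ be the set of good sites that are not movable, and put $J=G\cup\{j\}$.*

*Consider $\sigma\in W_{A'}$ with no teeth at $J$, such that $t$ is small and $(P_{\sigma,l})_{l\in J}$ is close to $(P_l)_{l\in J}$ on a large disc. There is a path $\sigma_\tau$ in $W_{A'}$, continuous in $(\sigma,t,\tau)$, with the following properties.*

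1. *We have $\sigma_0=\sigma$, each $\sigma_\tau$ retains the teeth of $\sigma$, and $\sigma_1$ has a tooth at $b_j$.*
2. *For $l\ne j$, the difference $P_{\sigma_\tau,l}-P_{\sigma,l}$ tends to zero with $t$, uniformly on any fixed disc where $P_{\sigma,l}$ is bounded.*

*Proof.* **Step 1: moving the leaf.** Put
$$N_0=\Big\lceil\frac{mM_1+2g+1}{1-4\theta}\Big\rceil,\qquad \Sigma_l=\big(N_0+2-m(M_1-\delta_0)\big)\infty+(m\delta_0+1)\sum u_p\quad(l\in J),$$
where the sum is over the common zeros of $P_l$. The degree of $\Sigma_l$ is $O(\theta M+\delta_0^2)$. So for $\theta$ small and $M$ large, $H^1(f_l^*T(-\Sigma_l))=0$ for all $l\in J$, and Proposition 5.3 applies to $f_j$. Let $f_\tau$ be the resulting path.

The map $\Theta$ is a submersion, and $f_\tau$ agrees with $f_j$ along $\Sigma_j$. So near each point of $\Sigma_j$ we can write $f_\tau=\Theta(P_j,h_\tau)$. Here $h_\tau$ is holomorphic and continuous in $\tau$, with $h_0=0$. At $\infty$ we have $h_\tau=O(u^{-N_0-1})$, since $\deg P_j\ge M_1-\delta_0$.

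The size of $h_\tau$ vanishes at the points of $\Sigma_j$. Choose small discs around the $u_p$, and a large radius $\varrho$, so that the size is uniformly small on these discs and on $|u|\ge\varrho$.

**Step 2: extending over the core.** Let the *core* be the complement in $B$ of the discs $|z_l|<t\varrho$, for $l\in J$. Let $\phi(u)$ be holomorphic on $|u|\ge\varrho$ and $O(u^{-N_0-1})$ at infinity. We extend it to a section of $\mathcal L(\sigma)^{-m}$ over the core.

Cut off $\phi(z_l/t)e_l^{-m}$ in the region $1/2\le|z_l|\le1$. The resulting $\bar\partial$-error is $O(t^{N_0+1})\|\phi\|$. Since $|G|\ge(1-4\theta)r$ and $|S|\le r$, the bundle
$$\mathcal L(\sigma)^{-m}\Big(N_0\sum_{l'\in G}b_{l'}-S\Big)$$
has degree at least $2g-1$. It varies in a compact family. So we can correct the error by the solution of minimal norm, with a uniform bound.

The extension is holomorphic on the core and vanishes on $S$. On the circle $|u|=\varrho$ it equals $\phi+O(t)\|\phi\|$ at the site $l$, and it is $O(t)\|\phi\|$ at the other sites of $J$. Its products with the sections $x_i(\sigma)^m$ are holomorphic functions. By the maximum principle, its size on the whole core is at most a constant times its size on these circles. This holds whatever $\sigma$ does on the core.

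**Step 3: matching.** For each $l\in J$, consider the matching problem of Construction 4.2 on the disc $|u|\le\varrho$, using $\sigma$ on the small discs. Add an unknown $\phi_l$ as in Step 2, and match along $|u|=\varrho$ with $\Theta(\sigma,h)$. Here $h$ is the sum of the extensions of the $\phi_l$.

Up to $O(t)$, these equations decouple into one problem for each site. At the site $j$, the limiting problem is solved by $(f_\tau,h_\tau)$. The cokernel of its linearization is a quotient of $H^1(f_\tau^*T(-\Sigma_j))=0$. The same holds at each site of $G$, with the constant path.

This remains valid at $\tau=1$. On the neck between the leaf and the tooth, a map to a coordinate chart is the sum of a power series in $u$ and a power series in $1/w$. Such maps form a Banach space independent of $\tau$, and we simply cut along two more circles.

As an approximate solution at $j$, take $(f_\tau,h_\tau)$, adjusted for small $\tau$ so that it starts at $(\sigma,0)$. At each site of $G$, take $(\sigma,0)$. The implicit function theorem, with a right inverse chosen site by site, gives $\sigma_\tau$. The corrections at the sites of $G$ are $O(t)$. We let the smoothing parameter at $b_j$ equal $t(1-\tau)$ near $\tau=1$.

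Surjectivity of the linearization also gives $H^1(\sigma_\tau^*T(-S))=0$. The old teeth lie in the core, so $\Theta$ preserves them. This proves (1).

**Step 4: the other leaves.** The pieces of $\sigma_\tau$ have lifts which differ along the circles by bounded units of winding number zero. Split the logarithms of these units into Laurent parts.

The only parts that cannot be absorbed inside $|u|\le\varrho$ are $O(1/u)$ at infinity, hence $O(t)$ on $|z_l|=1$. So $\mathcal L(\sigma_\tau)$ is obtained from $\mathcal L(\sigma)$ by regluing along the circles $|z_l|=1$ with functions $1+O(t)$. The standard frames therefore change by $1+O(t)$. At the sites other than $j$, the corrections themselves are $O(t)$. This proves (2). ∎

**Theorem 7.2** (Homological Movable Bend-and-Break). *There are $c,c'>0$ such that, for $\gamma\in\mathsf C$ and $i+|S|\le cd-c'$,*
$$\varinjlim_AH_i(W_A,\partial W_A)=0.$$
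*Here $A$ runs over the finite subsets of $B^\circ\setminus S$.*

*Proof.* We show that the map to $H_i(W_{A'},\partial W_{A'})$ is zero. Every point of $\widetilde K$ has at least $\theta r\ge i+1$ good movable sites. By compactness, we can choose finitely many instances of Lemma 7.1, which we call *moves*, such that every point of $\widetilde K$ lies in the domains of moves at $i+1$ distinct sites. Shrink the domains slightly so that this still holds.

By Proposition 6.2, a given class is represented by a family over a polyhedron $\Pi$ of dimension at most $i$, lying as close to $K$ as we wish. For each movable site consider the finite set of moves at that site, and let $\mathcal J$ be the join of these sets.

Triangulate $\Pi$ finely. Assign to each simplex the subjoin of the moves that are defined on its closed star. This subjoin has at least $i+1$ nonempty factors, so it is $(i-1)$-connected. It also contains the subjoins assigned to the faces of the simplex. By induction on skeleta there is a map $\Pi\to\mathcal J$ sending each simplex into its subjoin.

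Divide the barycentric coordinates of this map by their maximum. We obtain a function $\Pi\to[0,1]$ for each move, supported in its domain. At each point some function equals $1$, and the nonzero functions belong to distinct sites.

Perform the moves one after another, each for the time given by its function. By Lemma 7.1(2), earlier moves do not take the curve out of the domain of a later one when $t$ is small. Teeth are never lost, and at the end every curve has a tooth. So the relative cycle has been deformed into $\partial W_{A'}$. ∎

## 8. Stabilization

Fix $i\ge0$ and put $E_\alpha=H_i(\Gamma_\alpha(y),U_\alpha(y))$. Define the *depth* of $\alpha$ by
$$\ell(\alpha)=\max\{k\in\mathbb Z:\ \gamma-ks\in\mathsf C\}.$$
For a large constant $\Lambda$, we say that $(\alpha,y,i)$ is *in range* if
$$\ell(\alpha)\ge\Lambda(|S|+4i+\Lambda).$$
Since $d\ge\ell(\alpha)$, Corollary 3.2 and Theorem 7.2 apply to all the triples used below. Adding $s$ to $\alpha$ preserves the range.

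We prove by induction on $i$ that $E_\alpha=0$ in range. Throughout this section, assume the result in degrees $q<i$, and let $(\alpha,y,i)$ be in range.

Suppose $q<i$ and $|I|\le i-q+2$. Then $(\alpha-|I|s,(y,y'),q)$ is in range for every $y'\in\prod_{b\in I}\mathcal X_b$, because $|I|\le3(i-q)$ and $\Lambda\ge3$.

### 8.1. Adding a tooth is invertible

**Lemma 8.1.** *If $q<i$ and $|I|\le i-q+2$, then $H_q(D_I^{top},D_I)=0$. If $|I|\le2$, forgetting the teeth gives an isomorphism*
$$H_i(D_I^{top},D_I)\cong E_{\alpha-|I|s}.$$
*Moreover, every class in this group is represented by a family whose values over $I$ lie outside $Z$.*

*Proof.* Put $X=\prod_{b\in I}\mathcal X_b$. Evaluation to $X$ is a locally trivial fibration on continuous sections. By Corollary 3.2, we may restrict to the holomorphic sections at which it is a submersion. The fibers of the pair are then the pairs $(\Gamma(y,y'),U(y,y'))$, and the induction hypothesis applies to them.

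Stratify $X$ so that the algebraic maps involved are topological fibrations over each stratum [Ver76]. By the Thom isomorphism, a stratum of codimension $k$ contributes the homology of the pair over it, shifted by $2k$. The Serre spectral sequence now gives the vanishing.

For $|I|\le2$ it also shows that $H_i$ is computed over the open stratum, which we may take to avoid $Z$. There it is $H_0$ with coefficients in the local system formed by the groups $H_i$ of the fibers. Pulling back along a fibration with connected fibers does not change $H_0$. So Lemma 2.2 gives the isomorphism. ∎

For $b\in B^\circ\setminus S$, smoothing the tooth thus defines a map $\mathbf s:E_{\alpha-s}\to E_\alpha$. Since $\mathrm{ev}$ is a submersion, a compact family of teeth over $b$ can be moved to nearby points. So $\mathbf s$ is independent of $b$.

**Proposition 8.2.** *The map $\mathbf s:E_{\alpha-s}\to E_\alpha$ is an isomorphism.*

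*Proof.* Consider the analogue of (2.1) for the pairs $(D_I^{top},D_I)$, and pass to the limit over $A$. By Lemma 2.3 and Theorem 7.2, it converges to zero in total degree at most $i+1$. Lemma 8.1 then gives an exact sequence
$$\bigoplus_{\{b,b'\}}E_{\alpha-2s}\longrightarrow\bigoplus_bE_{\alpha-s}\longrightarrow E_\alpha\longrightarrow0.$$
The second map is $\mathbf s$ on each summand, so $\mathbf s$ is surjective.

The first map sends $\xi$ to $(\mathbf s\xi)_b-(\mathbf s\xi)_{b'}$. So the coordinates of any element of its image sum to zero. If $\mathbf s\xi=0$, then $\xi$ placed in a single summand lies in this image. Hence $\xi=0$. ∎

### 8.2. Adding many teeth kills every class

The following proof adapts [Ber26] to sections.

**Proposition 8.3.** *For each $\xi\in E_\alpha$ there is $k$ with $\mathbf s^k\xi=0$.*

*Proof.* Fix $b_0\in B^\circ\setminus S$. By Lemma 8.1, we can represent $\xi$ by a family of smooth sections $\sigma_p$ over a finite polyhedral pair $(\Pi,\Pi_0)$, together with teeth $R_p$ through $\sigma_p(b_0)$. For $p$ near $\Pi_0$, the section $\sigma_p$ lies in $U_\alpha(y)$ and is not contained in $Z$.

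Choose a simply connected open set $\Omega\subset B^\circ\setminus S$ of full measure containing $b_0$. Identify it conformally with a disc or the plane, centered at $b_0$.

**Step 1: the equation.** Choose an exponential map for $T$ which is smooth in the base point and holomorphic in the tangent vector. One obtains it by patching coordinate charts with a partition of unity. Let $v$ be a section of $\sigma_p^*T$ vanishing on $S$. After applying the inverse of the differential of $\exp$, we have
$$\bar\partial(\exp v)=\omega_p+\mathcal D_pv+Q_p(v).$$
Here $\omega_p=\bar\partial\sigma_p$, and $\mathcal D_p$ is a Cauchy–Riemann operator. The term $Q_p(v)=O(|v|^2)$ is holomorphic in $v$ and involves no derivatives.

Choose forms $\mathcal B_p(\chi)$, linear in $\chi\in\mathbb C^n$ and supported in a small disc of $\Omega$, which span the cokernel of $\mathcal D_p$. Take them to be zero near $\Pi_0$. Then $(v,\chi)\mapsto\mathcal D_pv+\mathcal B_p(\chi)$ has a continuous family of right inverses. They are compact operators from $L^4$ to $C^{1/4}\times\mathbb C^n$.

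Let $\psi$ be a cutoff function with compact support in $\Omega$, equal to $1$ outside a set of small measure. The equation
$$\mathcal D_pv+\mathcal B_p(\chi)+Q_p(v)+(1-\psi)\omega_p=0$$
has a small solution, which is zero near $\Pi_0$. Replacing $\sigma_p$ by $\exp v$, we may assume that every $\omega_p$ is supported in a concentric closed disc $\overline\Omega_1\subset\Omega$.

By jet transversality, we may also assume that no $\sigma_p$ maps a radial interval of $\Omega_1$ into $Z$. This requires only a perturbation over $\Omega_1$ and away from $\Pi_0$. We now choose $\mathcal D_p$, $Q_p$ and $\mathcal B_p$ anew for this family, with $\mathcal B_p$ supported in $\Omega_1$.

**Step 2: transporting teeth.** By Lemma 2.2(1), near every point there is a holomorphic family of teeth $R(x,a;w)$. We now place the attaching point at $w=0$, so that
$$R(x,a;w)=x+aw+O(w^2).$$
Indeed, the first jet of a very free curve can be varied freely. By rescaling $w$, we may let $a$ range over any given bounded set.

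Fix $(p,z)\in\Pi\times\overline\Omega_1$. Cover the image under $\sigma_p$ of the radius from $b_0$ to $z$ by local sections of $\mathrm{ev}$. Start with one through $R_p$, and end with $R(\cdot,0;\cdot)$. Consecutive sections can be joined by a homotopy near a point outside $Z$, where the fibers are connected.

This gives a rule for carrying a tooth along any path uniformly close to the given one. Cover $\Pi\times\overline\Omega_1$ by finitely many open sets $V_j\times B_j$, on each of which one such rule and one family $R_j$ apply. Let $\psi_j$ be a subordinate partition of unity.

**Step 3: cancelling $\bar\partial$.** Cover $\overline\Omega_1$ by a fine square grid. In each square, place disjoint discs of radius $\rho$ proportional to the mesh, one for each $j$ whose function $\psi_j$ is nonzero somewhere over that square.

On such a disc, with center $z_0$, replace $\exp v$ by
$$R_j\Big(\exp v,\ a;\ \varphi\big(|z-z_0|/\rho\big)\frac{\mu_j(p)\rho^2}{z-z_0}\Big).$$
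Here $\varphi$ equals $1$ on $[0,1/2]$ and vanishes near $1$. The function $\mu_j:\Pi\to[0,1]$ has compact support in $V_j$, and it equals $1$ wherever $\psi_j(p,\cdot)\ne0$.

The modified map is holomorphic if $\bar\partial(\exp v)$ equals a source term supported on the annuli. On each annulus this term is
$$-(a+O(\rho))\,\mu_j\rho^2\,\frac{\bar\partial\varphi}{z-z_0},$$
and its integral is $\pi\mu_j\rho^2(a+O(\rho))$.

Choose $a$ so that $\pi\rho^2a$ equals the area of the square times the value of $\psi_j(\omega_p-\mathcal B_p(\chi))$ at $z_0$, transported by the differential of $\exp$ at $v(z_0)$. Then $a$ is bounded and holomorphic in $(v,\chi)$. The equation becomes
$$\mathcal D_pv+\mathcal B_p(\chi)+Q_p(v)+\mathcal E_p(v,\chi)=0.$$

The error $\mathcal E_p$ is bounded. By Riemann summation it tends weakly to zero with $\rho$, uniformly in $p$ and on a small ball of $C^{1/4}\times\mathbb C^n$. The compact right inverse makes it small in norm. Cauchy's estimates then give a contraction on a smaller ball. We obtain a solution that is continuous in $p$ and tends to zero with $\rho$.

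The linearized equation is surjective at this solution. Every class in $H^1$ is represented by a form supported away from the discs. So the resulting holomorphic sections $\sigma$ satisfy $H^1(\sigma^*T(-S))=0$.

**Step 4: keeping the class constant.** Where $\mu_j(p)=0$, the inserted curve becomes the tooth $R_j(\cdot,0;\cdot)$, attached at a node. As $p$ moves further toward the boundary of $V_j$, carry this tooth to a fixed point near $b_0$ by the rule of Step 2. Outside $V_j$ leave it there, as a small deformation of $R_p$.

The teeth can travel along disjoint arcs close to the radii. To arrange this, put the centers on distinct rays. Then apply a homeomorphism supported in the discs which pushes each arc away from the sets $|z-z_0|\le\rho^{3/2}$ around the other centers. Outside these sets, our sections are uniformly close to $\sigma_p$. So the rules apply when $\rho$ is small.

We obtain a continuous family of unobstructed holomorphic combs of class $\alpha+ks$, where $k$ is the number of discs.

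Now decrease $a$, $\mu_j$ and $v$ to zero, and carry all the teeth back. Over $\Pi_0$ we have $a=0$, and we keep the curves holomorphic by continuing to solve the equation as the $\mu_j$ decrease. We extend the resulting path of sections $v$ over $\Pi$ by convexity. The final family is $\sigma_p$ with $k$ teeth at fixed points, which represents $\mathbf s^k\xi$.

Finally, smooth all the nodes, holomorphically on the initial family and over $\Pi_0$. This shows that $\mathbf s^k\xi$ is represented by a family lying in $U_{\alpha+ks}(y)$. So it vanishes. ∎

### 8.3. Proofs of the main results

**Theorem 8.4.** *If $(\alpha,y,i)$ is in range, then $H_i(\Gamma_\alpha(y),\mathrm{Sec}_\alpha(y))=0$.*

*Proof.* By Proposition 8.2, the map $\mathbf s^k:E_\alpha\to E_{\alpha+ks}$ is injective for every $k$. So Proposition 8.3 gives $E_\alpha=0$, completing the induction. By Corollary 3.2 we may replace $U_\alpha(y)$ by $\mathrm{Sec}_\alpha(y)$. ∎

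*Proof of Theorem 1.3.* Cover the given cone by finitely many closed cones, each contained, apart from the origin, in the interior of a convex admissible cone $\mathsf C$. On each of them, $\ell(\alpha)$ is bounded below by an increasing linear function of $d$.

Apply Theorem 8.4 with $S=\emptyset$. The range does not depend on the coefficient field. So the universal coefficient theorem gives the integral statement after increasing $c'$. ∎

*Proof of Corollary 1.5.* By Corollary 3.2, the free sections form a smooth dense open subset of $\mathrm{Sec}_\alpha$ with the same $H_0$. So it suffices to count the components of $\Gamma_\alpha$.

Cut $B$ along small circles around the points $b\notin B^\circ$. Let $X_b$ be the fiber of $\mathcal X_\lambda$ over $b$. The space of sections of $\mathcal X_\lambda$ over the disc at $b$ is weakly equivalent to $X_b$.

Since $F$ is simply connected, the spaces of sections over the circles and over the complement of the discs are connected. Their fundamental groups are the groups $H^1$ with coefficients in $H_2(F,\mathbb Z)$. The homotopy sequence for gluing shows that the components of the space of sections of $\mathcal X_\lambda$ form a torsor under
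$$H_2(F,\mathbb Z)_{mon}\Big/\sum_b\mathrm{im}\,H_1(X_b,\mathbb Z).$$
Here the subscript denotes coinvariants, and a loop in $X_b$ maps to the tube around it.

By the Gysin sequence, this group is the kernel of the degree map $H_2(\mathcal X_\lambda,\mathbb Z)\to\mathbb Z$. It acts by adding homology classes. Since $H_2(F,\mathbb Q)_{mon}$ injects into $N_1(\mathcal X)_{\mathbb Q}$, the components of numerical class $\alpha$ form a torsor under $H_2(\mathcal X_\lambda,\mathbb Z)_{tors}$.

The same injectivity shows that $H^2(\mathcal X_\lambda,\mathbb Q)$ is spanned by divisors. Hence $\mathrm{Br}(\mathcal X_\lambda)\cong H^3(\mathcal X_\lambda,\mathbb Z)_{tors}$, which has the same order as $H_2(\mathcal X_\lambda,\mathbb Z)_{tors}$. ∎
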